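\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\FC}{\textnormal{FC}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\ve}{\varepsilon}
\newcommand{\define}[1]{{\em #1}}

\title[Topological minimal self-joinings for non-amenable groups]{Topological minimal self-joinings of all orders for non-amenable groups}
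\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every countable non-amenable group has a free minimal subshift with topological minimal self-joinings of all orders. A tuple of points of this subshift has a dense orbit unless two of its entries differ by an element with finite conjugacy class, an exception that no action can avoid. Consequently, bounds on the order of topological minimal self-joinings, such as those of King for the integers and of Bitar, Donoso and Petite for finitely generated abelian groups and Heisenberg groups, can only hold for amenable groups.
\end{abstract}

\maketitle

\section{Introduction}

When a group $G$ acts on a compact space $X$, it also acts diagonally on each power $X^m$. The closed invariant subsets of these powers record the factors of the system, its automorphisms, and every other closed relation among its points. It is natural to ask how few such sets there can be. Following Rudolph's work in ergodic theory \cite{Rudolph}, del Junco \cite{delJunco} initiated the study of \define{topological minimal self-joinings} (TMSJ). An infinite system has $m$-fold TMSJ if any $m$ points taken from distinct orbits form a tuple with dense orbit in $X^m$.

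For $\Z$-actions, King \cite{King} built a system with $2$-fold TMSJ, and Weiss \cite{Weiss} showed that such systems are abundant. King also found an obstruction with no counterpart in ergodic theory: $4$-fold TMSJ is impossible. Its source is non-determinism. There is always a pair of points that stays close in the future and a pair that stays close in the past, and the two pairs are almost never apart at the same time. Bitar, Donoso and Petite \cite{BDP} recently carried this argument over to other groups, by covering them with boundedly many non-deterministic half-spaces in the sense of Boyle and Lind \cite{BoyleLind}. They ruled out $(2d+2)$-fold TMSJ for finitely generated abelian groups of rank $d$, and $(4d+2)$-fold TMSJ for the Heisenberg group $H_{2d+1}(\Z)$.

Every infinite system, over any infinite countable group, has non-deterministic horoballs (see \cite[Theorem A]{BDP}). This raises the question of which groups obey a theorem like King's, and which admit TMSJ of all orders. The known groups of the second kind come with a special action. They include Thompson's group $V$ and the other groups with a deeply transitive action in the sense of Kra and Schmieding \cite{KraSchmieding}, as observed in \cite[Section 5.3]{BDP}. They also include infinite direct sums of finite abelian groups, by work of Kanigowski, Kasprzak and Lorenzo-Laguno \cite{KKL}. In this paper we answer the question for all non-amenable groups.

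\subsection*{Self-joinings of all orders}
Let $\FC(G)$ be the subgroup of elements with finite conjugacy class. If $c\in\FC(G)$, the orbit of a pair $(x,T^cx)$ stays in a finite union of graphs, so it is not dense when $X$ is infinite \cite[Remark 5.3]{BDP}. Our main result states that a non-amenable group imposes no other restriction.

\begin{thmx}\label{thm:A}
Let $G$ be a countable non-amenable group. There is a free minimal subshift $(X,T,G)$ such that, for every $m\geq1$, a tuple $(x_1,\dots,x_m)$ has a dense orbit in $X^m$ if and only if $x_1,\dots,x_m$ lie in distinct $\FC(G)$-orbits. In particular, $(X,T,G)$ has TMSJ of all orders.
\end{thmx}

The group need not be finitely generated or contain a free subgroup. Theorem \ref{thm:A} applies to free groups, to $\mathrm{SL}_3(\Z)$, to non-amenable torsion groups, and to $F_2\times H$ for any countable group $H$.

The notion mainly studied in \cite{BDP} is that of \define{strong} TMSJ (sTMSJ), where the points are only required to lie in distinct orbits of the center $Z(G)$. For this notion we obtain the following.

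\begin{thmx}\label{thm:B}
Every countable non-amenable group $G$ admits a system with $\infty$-fold sTMSJ. The system can be chosen free if and only if $\FC(G)=Z(G)$.
\end{thmx}

Recall that $G$ is \define{ICC} if $\FC(G)$ is trivial. Frisch, Tamuz and Vahidi Ferdowsi \cite{FTV} proved that countable ICC groups have faithful minimal proximal actions, and Glasner, Tsankov, Weiss and Zucker \cite{GTWZ} obtained free ones. In such an action, any finite set of points can be moved close to any one point. For non-amenable groups we can prescribe a separate destination for each point.

\begin{thmx}\label{thm:C}
Every countable non-amenable ICC group has a free subshift $X$ on which it acts minimally on $m$-tuples of distinct points, for every $m$. The closed invariant subsets of $X^m$ are exactly the unions of sets defined by equalities between coordinates. In particular, $X$ is proximal and prime, and has no non-trivial automorphism.
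\end{thmx}

\subsection*{Relays and the strategy of the proof}
In our configurations certain group elements act as \define{relays}. A relay $g$ reads the configuration in a large window around $g$. For most elements $s$ of a finite set $S$, it then writes near $sg$ a pattern which is a pseudo-random function of what it has read. If $m$ configurations have a relay at the same place and differ in its window, then some $s$ shows any prescribed $m$-tuple of patterns.

Three requirements compete here. Any $m$ configurations must have a common relay in a fixed finite set $Y$, so the window is at least as large as $Y$. There must be many more outputs than sites read, so $|S|$ is much larger than $|Y|$. Finally, the outputs of different relays must not collide. In an amenable group a density count makes these requirements incompatible. The heart of the paper is Proposition \ref{prop:relays}, which meets all three in any non-amenable group, with $|Y|$ an arbitrarily small power of $|S|$.

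Its proof combines three ideas from elsewhere. The first is the amplification of expanders by wide replacement walks, due to Ben-Aroya and Ta-Shma \cite{BenAroyaTaShma,TaShma} and extended to operators by Jeronimo, Mittal, Roy and Wigderson \cite{JMRW}. The second is the use of saturated packings filled with random markers, from \cite{FTV}. The third is the Lov\'asz Local Lemma, whose use for building subshifts on general groups can be seen in \cite{ABT,BernshteynFrisch}.

A second difficulty is that the outputs of a relay are read by other relays, at infinitely many scales. We resolve this by means of a height function, along which information only flows upwards.

\subsection*{Organization of the paper}
Section \ref{sec:background} collects definitions and classical tools. Section \ref{sec:expansion} is combinatorial and produces the relays. In Section \ref{sec:construction} we define the local constraints of the subshift and prove that they can be satisfied. Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C} are deduced in Section \ref{sec:TMSJ}.

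\section{Preliminaries and Background}\label{sec:background}

\subsection{Groups and their regular representations}
All groups are countable, and $1_G$ denotes the identity of $G$. The subgroup $\FC(G)$ is normal. It is also amenable, since its finitely generated subgroups are virtually abelian.

Let $\lambda$ be the left regular representation on $\ell^2(G)$. For a finitely supported function $\mu\geq0$ on $G$ put $\lambda(\mu)=\sum_g\mu(g)\lambda(g)$, and for a finite set $S$ put $\|S\|=\|\lambda(\mathbf 1_S)\|=\|S^{-1}\|$. By Kesten's theorem \cite{Kesten}, a non-amenable group has a finite subset with $\|S\|<|S|$. The norm $\|\lambda(\mu)\|$ is monotone in $\mu$ and is at least $\|\mu\|_2$. It does not decrease when $\mu$ is pushed to a quotient group, as one sees by replacing a vector with its $\ell^2$-norms on the cosets of the kernel.

\begin{lemma}\label{lem:neumann}
Let $G$ be infinite and let $H\subseteq G\setminus\FC(G)$ be finite. There are arbitrarily large finite sets $Y_0\subseteq G$ such that the sets $y^{-1}Hy$, $y\in Y_0$, are pairwise disjoint.
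\end{lemma}

\begin{proof}
For $v\in H$ and $u\in G$, the set $\{y\mid y^{-1}vy=u\}$ is empty or is a coset of a subgroup of infinite index. By B.~H.~Neumann's lemma \cite{Neumann}, finitely many such cosets and finitely many points cannot cover $G$. So the elements of $Y_0$ can be chosen one at a time.
\end{proof}

\subsection{Topological minimal self-joinings}
A \define{system} $(X,T,G)$ is an action $g\mapsto T^g$ of $G$ by homeomorphisms of a compact metric space. It is \define{free} if $T^gx\neq x$ for all $x\in X$ and $g\neq1_G$, and \define{prime} if every factor map is injective or constant. It is conjugate to a subshift exactly when it is zero-dimensional and expansive.

\begin{definition}[{\cite[Section 5]{BDP}}]
An infinite system has \define{$m$-fold TMSJ} if every $m$-tuple of points from distinct $G$-orbits has a dense orbit in $X^m$. It has \define{$m$-fold sTMSJ} if this holds for points from distinct $Z(G)$-orbits. We write $\infty$-fold when the property holds for all $m$.
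\end{definition}

\subsection{Combinatorial and probabilistic tools}
We use the following standard facts, for which we refer to \cite{AlonSpencer}.
\begin{itemize}
\item (Tur\'an) If a reflexive symmetric relation on $n$ points consists of $t$ ordered pairs, then there are at least $n^2/t$ pairwise unrelated points.
\item (Chernoff) A binomial variable $Z$ with mean $\mu$ satisfies $\mathbb P(Z\geq2\mu)\leq e^{-\mu/3}$ and $\mathbb P(Z\leq\mu/2)\leq e^{-\mu/8}$. The average of $d$ independent uniform signs exceeds $\vartheta$ in absolute value with probability at most $2e^{-d\vartheta^2/2}$.
\item (Local Lemma) Consider countably many independent finite-valued random variables, and countably many events, each determined by finitely many of the variables. Suppose that each event has probability at most $p$ and shares variables with at most $\Delta$ others. If $ep(\Delta+1)\leq1$, then some assignment avoids all the events. The countable case follows from the finite one by compactness.
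\end{itemize}

\section{Expansion and relays in non-amenable groups}\label{sec:expansion}

Throughout this section $G$ is non-amenable and $L\subseteq G$ is a finite symmetric set containing $1_G$. The set $L$ will measure how close two outputs are allowed to be. Our goal is the following statement.

\begin{proposition}\label{prop:relays}
Let $m\in\N$ and $\ve,\eta\in(0,1)$. For every large enough $N$ there are finite sets $S,Y\subseteq G$, a set $M\subseteq G$, and subsets $S(g)\subseteq S$ for $g\in M$, with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item\label{it:size} $|S|=N$, $\|S\|\leq N^{1/2+\eta}$, $1_G\in Y$, $|Y|\leq N^\eta$, and $|S(g)|\geq(1-\ve)N$ for all $g\in M$.
\item\label{it:common} For all $\tau_1,\dots,\tau_m\in G$ there is $y\in Y$ such that $y\tau_1,\dots,y\tau_m\in M$.
\item\label{it:disjoint} If $g,g'\in M$, $s\in S(g)$, $s'\in S(g')$ and $s'g'=usg$ with $u\in L$, then $s=s'$ and $u\in\FC(G)$.
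\end{enumerate}
\end{proposition}

\subsection{Almost Ramanujan sets}
We first find sets whose norm is close to the smallest possible value $|S|^{1/2}$. Apart from the separation condition, the next lemma is the operator amplification of \cite{JMRW} applied to a regular representation. We give a proof, which uses a simplified form of the walk in \cite{TaShma}.

\begin{lemma}\label{lem:ramanujan}
Let $\eta>0$. For every large enough $N$ there is $S\subseteq G$ with $|S|=N$ and $\|S\|\leq N^{1/2+\eta}$, such that $s'^{-1}us\notin\FC(G)$ for all $u\in L$ and all distinct $s,s'\in S$.
\end{lemma}

\begin{proof}
We work in the non-amenable group $\Gamma=G/\FC(G)$. Take the set given by Kesten's theorem, pad it with copies of the identity to a list whose length is a power of $2$, and form all products of a fixed large length. This gives a list of $2^b$ elements over which the average of $\lambda$ has norm at most $1/2$.

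Let $t,w$ be positive integers to be chosen, and put $\vartheta=2^{-t}$. The products of $t$ entries of the list form a family $(\gamma_a)_{a\in\mathcal A}$, indexed by $\mathcal A=(\Z/2\Z)^{bt}$, such that $\Theta=|\mathcal A|^{-1}\sum_a\lambda(\gamma_a)$ has norm at most $\vartheta$. Let $\mathcal V=\mathcal A^w$ and $d=4btw\,4^t$. By Chernoff's bound and a union bound, there are $\xi_1,\dots,\xi_d\in\mathcal V$ over which every non-trivial character of $\mathcal V$ has average at most $\vartheta$ in absolute value.

Let $\sigma$ be the cyclic shift of the $w$ coordinates of $\mathcal V$. To $v_0\in\mathcal V$ and $j_1,\dots,j_n\in\{1,\dots,d\}$ associate the walk $v_i=\sigma v_{i-1}+\xi_{j_i}$ and the element
\[\gamma_{v_{n-1}(1)}\cdots\gamma_{v_1(1)}\gamma_{v_0(1)}\in\Gamma,\]
where $v(1)$ is the first coordinate of $v$. Let $\Theta_n$ be the average of $\lambda$ over this list of $|\mathcal V|d^n$ elements. If $n\leq w$ and the $j_i$ are fixed, then $v_0(1),\dots,v_{n-1}(1)$ are translates of distinct coordinates of $v_0$. Therefore
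\begin{equation}\label{eq:short}
\Theta_n=\Theta^n\qquad\text{for }n\leq w.
\end{equation}

On $\ell^2(\Gamma)\otimes\ell^2(\mathcal V)$ consider the unitary $U(\psi\otimes\delta_v)=\lambda(\gamma_{v(1)})\psi\otimes\delta_{\sigma v}$, and the average $Q$ of the translations by $\xi_1,\dots,\xi_d$ in the second factor. Then $Q=J+E$, where $J$ is the orthogonal projection onto the vectors that are constant in $v$, and $\|E\|\leq\vartheta$. Identifying the range of $J$ with $\ell^2(\Gamma)$, and expanding each $Q$, we get
\[\Theta_n=JU(QU)^{n-1}J=\sum_{n_1+\dots+n_i=n}F_{n_1}\cdots F_{n_i},\qquad F_j=JU(EU)^{j-1}J,\]
where the sum runs over the $2^{n-1}$ compositions of $n$. By \eqref{eq:short} and induction, $F_1=\Theta$ and $F_j=0$ for $2\leq j\leq w$. For $j>w$ we have $\|F_j\|\leq\vartheta^{j-1}$. Thus $\|F_j\|\leq\vartheta^{j(1-1/w)}$ for all $j$, and $\|\Theta_n\|\leq(2\vartheta^{1-1/w})^n$.

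Fix $\delta\in(0,1/2)$ with $(1/2+\delta)/(1-2\delta)<1/2+\eta$. Choosing $w>1/\delta$ and then $t$ large, we have $2\vartheta^{1-1/w}\leq d^{-1/2+\delta}$. The multiplicity function $\mu$ of our list then satisfies
\[\|\lambda(\mu)\|\leq|\mathcal V|\,d^{n(1/2+\delta)}.\]
Call two entries $\gamma,\gamma'$ of the list related if $\gamma'=u\gamma$ in $\Gamma$ for some $u\in L$. The number of related ordered pairs is at most $\sum_{u\in L}\langle\lambda(u)\mu,\mu\rangle\leq|L|\,\|\lambda(\mu)\|^2$. By Tur\'an's theorem, at least $d^{n(1-2\delta)}/|L|$ entries are pairwise unrelated. Take the least $n$ for which this number is at least $N$, and let $S\subseteq G$ consist of lifts of $N$ such entries. Then $S$ satisfies the separation condition, and $\|S\|\leq\|\lambda(\mu)\|=O(N^{(1/2+\delta)/(1-2\delta)})$.
\end{proof}

\subsection{Green functions and packings}
The usual Green function turns bounds on norms into pointwise inequalities.

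\begin{lemma}\label{lem:green}
Let $(A_j)$ be a countable family of finite subsets of $G$, and let $\beta_j>0$ satisfy $\sum_j\|A_j\|/\beta_j\leq1/4$. There is a strictly positive $f\in\ell^2(G)$ such that
\[\sum_{s\in A_j}\big(f(sg)+f(s^{-1}g)\big)\leq\beta_jf(g)\qquad\text{for all $j$ and all }g\in G.\]
\end{lemma}

\begin{proof}
The operator $\Phi=\sum_j\beta_j^{-1}\sum_{s\in A_j}(\lambda(s)+\lambda(s^{-1}))$ preserves positivity and has norm at most $1/2$. Take a strictly positive $f_0\in\ell^2(G)$ and put $f=\sum_{i\geq0}\Phi^if_0$. Then $\Phi f\leq f$.
\end{proof}

The next lemma is a version, with $m$ sizes of tiles, of the saturated packings of \cite{FTV}.

\begin{lemma}\label{lem:tiles}
Let $B\subseteq G$ be finite and symmetric with $1_G\in B$, and let $Y=B^{3^m}$. There is a family of disjoint subsets of $G$, called tiles, each contained in a right translate of $Y$, with the following property. For all $\tau_1,\dots,\tau_m\in G$ there is $z\in G$ such that $Bz\subseteq Y$ and each $Bz\tau_a$ is contained in a tile.
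\end{lemma}

\begin{proof}
For $j=m-1,\dots,0$ in turn, add a maximal family of sets $B^{3^j}g$ that are disjoint from each other and from the tiles already chosen. By maximality, each set $B^{3^j}g$ meets a tile $B^{3^i}g'$ with $i\geq j$. That tile is a union of right translates of $B^{3^j}$, and one of them meets $B^{3^j}g$. Hence $B^{3^{j+1}}g$ contains a right translate of $B^{3^j}$ that lies in a tile.

Put $z_0=1_G$. For $a=1,\dots,m$, apply this with $j=m-a$ and $g=z_{a-1}\tau_a$. We get $z_a$ such that $B^{3^{m-a}}z_a\subseteq B^{3^{m-a+1}}z_{a-1}$ and $B^{3^{m-a}}z_a\tau_a$ lies in a tile. Take $z=z_m$.
\end{proof}

\subsection{Construction of the relays}
After discarding a few outputs of each element, the total number of collisions per output will be at most a tiny power $P$ of $N$. A random set of density $P^{-3}$ then has almost no collisions. It is still dense enough to satisfy \ref{it:common} with $|Y|$ polynomial in $P$.

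\begin{proof}[Proof of Proposition \ref{prop:relays}]
Put $\alpha=\eta/(3^m(3m+11))$, $P=N^\alpha$ and $q=\lceil8/\alpha\rceil$. All estimates are for $N$ large, with $G,L,m,\ve,\eta$ fixed. Let $S$ be given by Lemma \ref{lem:ramanujan} with $\|S\|\leq N^{1/2}P^{1/4}$.

\smallskip
\noindent\textbf{Step 1: counting collisions.}
Let $f$ be given by Lemma \ref{lem:green} for the single set $S$ and $\beta=4\|S\|$. Call $(s,g)\in S\times G$ \define{outgoing} if
\[f(sg)\leq\frac{2\beta}{\ve N}f(g).\]
Since $\sum_sf(sg)\leq\beta f(g)$, for each $g$ at most $\ve N/2$ pairs $(s,g)$ are not outgoing. Since $\sum_sf(s^{-1}z)\leq\beta f(z)$, each $z\in G$ equals $sg$ for at most $2\beta^2/(\ve N)\leq32P^{1/2}/\ve$ outgoing pairs. So the weights
\[w(g,g')=\frac1N\,\#\{(s,u,s')\in S\times L\times S\mid usg=s'g'\text{ and }(s',g')\text{ is outgoing}\}\]
satisfy
\begin{equation}\label{eq:total}
\sum_{g'\in G}w(g,g')\leq32|L|P^{1/2}/\ve\leq P.
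\end{equation}
Moreover $w(g,vg)\leq\bar w(v)$, where $\bar w=N^{-1}\lambda(\mathbf 1_{S^{-1}})\lambda(\mathbf 1_L)\mathbf 1_S$. We have $\|\bar w\|_2\leq|L|P^{1/4}\leq P^{1/2}$, so the set
\[H_0=\{v\in G\mid\bar w(v)>1/P\}\]
has at most $P^3$ elements. Put $H=H_0\setminus\FC(G)$, and take $Y_0$ from Lemma \ref{lem:neumann} with $|Y_0|=\lceil P^{3m+7}\rceil$. Let $B$ be the smallest symmetric set containing $1_G$, $Y_0$ and $HY_0$. Then $|B|\leq P^{3m+11}$, so $Y=B^{3^m}$ satisfies $|Y|\leq N^\eta$.

\smallskip
\noindent\textbf{Step 2: a small family of marker sets.}
Let $\rho=P^{-3}$ and $J=\lceil P^{3q+1}\rceil$. We claim that there are $C_1,\dots,C_J\subseteq Y$ such that:
\begin{enumerate}[label=(\roman*)]
\item for all $t_1,\dots,t_m\leq J$ and $c_1,\dots,c_m\in Y$ with $Bc_a\subseteq Y$, there is $y\in Y_0$ such that $yc_a\in C_{t_a}$ and $Hyc_a\cap C_{t_a}=\emptyset$ for every $a$;
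\item for $1\leq j\leq q$, each $j$-element subset of $Y$ is contained in $C_t$ for at most $(2\rho)^jJ$ indices $t$.
\end{enumerate}
Put each element of $Y$ in each $C_t$ independently with probability $\rho$. As $\rho^jJ\geq P$, a given subset violates (ii) with probability at most $e^{-P/3}$.

Now fix the data in (i). By the choice of $Y_0$, at most $m^2$ elements $y\in Y_0$ satisfy $c_ac_{a'}^{-1}\in y^{-1}Hy$ for some $a,a'$. For any other $y$, no point $yc_a$ lies in a set $Hyc_{a'}$. The event that $y$ works therefore has probability at least $\rho^m(1-\rho)^{m|H|}\geq(\rho/4)^m$. This event only concerns the points of $\bigcup_a(H\cup\{1_G\})yc_a$, and this set meets the corresponding set of at most $4m^2P^6$ elements of $Y_0$. We can thus select at least $(|Y_0|-m^2)/(4m^2P^6)$ independent events. They all fail with probability at most $e^{-cP}$, where $c>0$ depends only on $m$.

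The number of instances of (i) and (ii) is bounded by a fixed power of $P$, so the claim follows from a union bound. From now on $C_1,\dots,C_J$ are fixed.

\smallskip
\noindent\textbf{Step 3: the set $M$.}
Take the tiles of Lemma \ref{lem:tiles}, and for each tile $F$ fix $g_F$ with $F\subseteq Yg_F$. Give the tiles independent uniform labels $t(F)\in\{1,\dots,J\}$, and put
\[M_0=\bigcup_F\big(F\cap C_{t(F)}g_F\big),\qquad M=\{g\in M_0\mid Hg\cap M_0=\emptyset\}.\]
Property \ref{it:common} holds whatever the labels are. Indeed, given $\tau_1,\dots,\tau_m$, take $z$ with $Bz\subseteq Y$ and tiles $F_a\supseteq Bz\tau_a$. Apply (i) to $t_a=t(F_a)$ and $c_a=z\tau_ag_{F_a}^{-1}$. The resulting $y$ satisfies $yz\in Y$. Since $yz\tau_a$ and $Hyz\tau_a$ lie in $F_a$, we get $yz\tau_a\in M$ for all $a$.

\smallskip
\noindent\textbf{Step 4: choosing the labels.}
For $g\in G$ let
\[Z_g=\sum_{g'\in M_0\setminus H_0g}w(g,g').\]
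By (ii) and the independence of the labels, any $j\leq q$ distinct elements all belong to $M_0$ with probability at most $(2\rho)^j$. Expand $Z_g^q$ as a sum over $q$-tuples, use this bound, and sum over one entry at a time, starting from the last. By \eqref{eq:total}, the values that differ from all earlier entries contribute at most $2\rho P$. The values that repeat an earlier entry contribute at most $q/P$, because $w(g,g')\leq1/P$ for $g'\notin H_0g$. Hence
\[\mathbb E\,Z_g^q\leq(2\rho P+q/P)^q,\qquad\text{and}\qquad\mathbb P(Z_g>\ve/2)=O(P^{-q})=O(N^{-8}).\]
The variable $Z_g$ depends only on the labels of the tiles meeting $S^{-1}LSg$. If $Z_g$ and $Z_{g'}$ share a tile, then $g'\in(S^{-1}LS)Y^2(S^{-1}LS)g$, a set with at most $N^7$ elements. By the Local Lemma we can fix labels such that $Z_g\leq\ve/2$ for every $g$.

For $g\in M$, let $S(g)$ be the set of $s$ such that $(s,g)$ is outgoing and no triple $(s,u,s')$ is counted in $Z_g$. Then $|S(g)|\geq(1-\ve)N$, which completes \ref{it:size}. In the situation of \ref{it:disjoint} we have $g'=vg$ with $v=s'^{-1}us$. The triple $(s,u,s')$ is not counted in $Z_g$, so $v\in H_0$. The definition of $M$ gives $v\notin H$. Thus $v\in\FC(G)$. By the separation condition in Lemma \ref{lem:ramanujan}, $s=s'$, and then $u=svs^{-1}\in\FC(G)$.
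\end{proof}

\section{Construction of the subshift}\label{sec:construction}

In this section $G$ is a fixed non-amenable group. We define a sequence of local constraints, called levels, each based on one application of Proposition \ref{prop:relays}. We then show that arbitrarily large patterns satisfy almost all of them (Proposition \ref{prop:blocks}).

\subsection{Patterns}
Enumerate $G\setminus\{1_G\}=\{\gamma_1,\gamma_2,\dots\}$. A \define{site} is an element of $\N\times G$, and the \define{neighbors} of $(i,g)$ are $(i,\gamma_i^{\pm1}g)$. Let $\Omega$ be the compact space of maps $\N\times G\to\{0,1,2\}$ that take different values at neighboring sites, with the action
\[(T^gx)(i,g')=x(i,g'g).\]
Put $D_k=\{1_G,\gamma_1^{\pm1},\dots,\gamma_k^{\pm1}\}$ and $V_k=\{1,\dots,k\}\times D_k$. Looking at the sites $(i,1_G)$, we see that
\begin{equation}\label{eq:free}
T^cx\text{ and }x\text{ differ on }V_k\qquad\text{for all }x\in\Omega\text{ and }c\in D_k\setminus\{1_G\}.
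\end{equation}
In particular the action on $\Omega$ is free.

A \define{pattern} is a map from a finite set of sites to $\{0,1,2\}$ that takes different values at neighboring sites. We write $p\subseteq p'$ if $p'$ extends $p$. Each site has at most two neighbors, so a pattern extends to any larger set of sites, and to a point of $\Omega$. The \define{support} of a set of sites is its projection to $G$, and the support of a pattern is that of its domain. A pattern \define{meets} a subset of $G$ if its support does. Sets of sites and patterns are translated on the right, by $(i,g')g=(i,g'g)$. Thus $p\subseteq T^gx$ if and only if $pg\subseteq x$.

\subsection{The levels}\label{sec:levels}
Levels are indexed by $n\geq1$ and are grouped in \define{batches}
\[I_k=\{n\mid k^2\leq n<(k+1)^2\},\qquad k\geq1.\]
By induction on $n$ we define a finite set $R_n\subseteq G$, called the range, and what it means for a pair $(n,g)$ to be \define{resolved} in a pattern (Definition \ref{def:resolved}). We start with $R_0=\{1_G\}$ and $h_0=1$.

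\begin{definition}
A pattern is \define{$k$-safe} if for every $g\in G$ there is at most one $n\in I_k$ such that $(n,g)$ is not resolved in it. The \define{library} $\cB_l$ is the finite set of patterns with domain in $V_l$ that are $k$-safe for all $k<l$. A \define{block} is a pattern that is $k$-safe for all $k$.
\end{definition}

Note that $\cB_l$ depends only on the levels $n<l^2$. Every pair will be resolved in the empty pattern, so $\emptyset\in\cB_l$.

Let $n\in I_k$ and suppose that the lower levels have been defined. Put
\[K_n=D_kR_{n-1}R_{n-1}^{-1}D_k,\]
and let $E_n$ be the union of the conjugacy classes of the elements of $K_nK_n\cap\FC(G)$. Both sets are finite and symmetric and contain $1_G$. The sets $E_n$ account for the collisions permitted by Proposition \ref{prop:relays}\ref{it:disjoint}, and are trivial when $G$ is ICC. Choose $\nu\geq n$ with $E_nE_n\subseteq D_\nu$, and put
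\[\theta_n=\frac1{2k}\Big((k+1)^{|E_nE_n|}\max_{l\leq k}|\cB_l|\Big)^{-k},\qquad\ve_n=\frac{\theta_n}{3k}.\]

Apply Proposition \ref{prop:relays} with $L=K_nK_n$, $m=k$, $\ve=\ve_n/2$, $\eta=1/200$ and a large integer $N_n$. It gives sets $S_n$, $Y_n$, $M_n$ and $S_n(g)$. The elements of $S_n$ are called \define{letters}. Define
\[W_n=V_\nu Y_n^{-1}E_nE_n,\qquad U_n=K_n\cup Y_n\cup\supp W_n,\qquad R_n=(U_n\cup K_nS_n)Y_n,\]
\[h_n=\tfrac1{100}\log N_n,\qquad\beta_n=\tfrac12\ve_ne^{h_n}N_n^{1/2}.\]
The set of sites $W_n$ is the \define{window}. Both $|W_n|$ and $|U_n|$ are $O(N_n^{1/200})$, with constants that do not depend on $N_n$. We take $N_n$ so large that the next lemma applies and
\begin{equation}\label{eq:large}
k|D_k||K_n|\leq\ve_nN_n,\qquad h_n\geq8h_{n-1},\qquad\frac{|U_n|}{e^{h_n}}+\frac{\|S_n\|}{\beta_n}\leq2^{-n-2}.
\end{equation}

\begin{lemma}\label{lem:rules}
If $N_n$ is large enough, one can assign to each $s\in S_n$ an order $l(s)\in\{1,\dots,k\}$ and a map $\phi_{n,s}\colon\Omega\to\cB_{l(s)}$, depending only on the sites in $W_n$, such that the following hold.
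\begin{enumerate}[label=\textup{(R\arabic*)}]
\item\label{R1} If $\phi_{n,s}(x)\neq\emptyset$, then $\phi_{n,s}(T^cx)=\emptyset$ for all $c\in E_{l(s)^2}\setminus\{1_G\}$.
\item\label{R2} For each $x$, there are at most $l(s)$ elements $c\in E_n$ with $\phi_{n,s}(T^cx)\neq\emptyset$.
\item\label{R3} Let $m\leq l\leq k$. Let $x_1,\dots,x_m\in\Omega$ be such that $T^cx_a$ and $x_{a'}$ differ on $V_n$ whenever $a\neq a'$ and $c\in E_{l^2}$. Then for all $y\in Y_n$ and $b_1,\dots,b_m\in\cB_l$, at least $\theta_nN_n$ letters $s$ satisfy $\phi_{n,s}(T^yx_a)=b_a$ for every $a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Independently for each letter, choose uniformly an order $l$, patterns $e_1,\dots,e_l\in\cB_l$, and a function $\psi$ from the patterns with domain $V_\nu Y_n^{-1}$ to $\{0,\dots,l\}$. Write $\psi(x)$ for its value on the restriction of $x$. Put $\phi_{n,s}(x)=e_a$ if
\[\psi(x)=a\geq1,\qquad\psi(T^cx)=0\ \text{ for }c\in E_{l^2}\setminus\{1_G\},\qquad\psi(T^cx)\neq a\ \text{ for }c\in E_nE_n\setminus\{1_G\},\]
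and put $\phi_{n,s}(x)=\emptyset$ if there is no such $a$. This map depends only on $W_n$. The second condition gives \ref{R1}, and the third gives \ref{R2}.

Fix the data in \ref{R3} and let $z_a=T^yx_a$. We have $T^cz_a=T^yT^{y^{-1}cy}x_a$, the sets $E_{l^2}$ and $E_nE_n$ are invariant under conjugation, and the restriction of $T^yx$ to $V_\nu Y_n^{-1}$ determines that of $x$ to $V_\nu$. Hence, on $V_\nu Y_n^{-1}$, the point $T^cz_a$ differs from $z_{a'}$ when $a\neq a'$ and $c\in E_{l^2}$. By \eqref{eq:free}, it differs from $z_a$ when $c\in E_nE_n\setminus\{1_G\}$.

It follows that a letter is suitable as soon as its order is $l$, $e_a=b_a$ and $\psi(z_a)=a$ for all $a\leq m$, and $\psi$ vanishes on all the other restrictions of the points $T^cz_a$, $c\in E_nE_n$. This prescribes at most $k|E_nE_n|$ values of $\psi$, so it has probability at least $2\theta_n$. Thus fewer than $\theta_nN_n$ letters are suitable with probability at most $e^{-\theta_nN_n/4}$. This event is determined by the patterns $b_a$ and by the restrictions of the $z_a$ to $W_n$, for which there are $\exp(O(N_n^{1/200}))$ possibilities. A union bound finishes the proof.
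\end{proof}

If the domain of a pattern $p$ contains $W_ng$, let $\phi_{n,s}[p,g]=\phi_{n,s}(T^gx)$, where $x\in\Omega$ is any extension of $p$. We use the same notation when $p$ is a point of $\Omega$.

\begin{definition}\label{def:resolved}
Let $p$ be a pattern or a point of $\Omega$, and let $g\in G$. The pair $(n,g)$ is
\begin{itemize}
\item \define{correct} in $p$ if $p$ is defined on $W_ng$, and $\phi_{n,s}[p,g]\,sg\subseteq p$ for all but at most $2\ve_nN_n$ letters $s\in S_n$;
\item \define{served} in $p$ if there is $\tau\in G$ such that $(n,yg)$ is correct for every $y\in Y_n$ with $y\tau\in M_n$;
\item \define{open} in $p$ if, for every $y\in Y_n$, $p$ meets $K_nsyg$ for at most $\ve_nN_n$ letters $s\in S_n$;
\item \define{resolved} in $p$ if it is served or open.
\end{itemize}
\end{definition}

This completes the induction. Informally, a pair is resolved if its relays have done their work or still have room to do it. The four properties are invariant under translating $p$ and $g$ together, and depend only on the restriction of $p$ to $\N\times R_ng$. A pair that is served in $p$ is served in every extension of $p$.

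We have $1_G\in R_{n-1}\subseteq K_n\subseteq R_n$. By the definition of $K_n$, for $n\in I_k$, $j<n$ and $g,z\in G$,
\begin{equation}\label{eq:zone}
R_jg\cap D_kz\neq\emptyset\quad\Longrightarrow\quad R_{n-1}g\subseteq K_nz.
\end{equation}

\subsection{The height function}

\begin{lemma}\label{lem:height}
There is a function $\hgt\colon G\to\R$ with finite sublevel sets such that, for all $n\geq1$ and $g\in G$,
\begin{enumerate}[label=\textup{(H\arabic*)}]
\item\label{H1} $|\hgt(ug)-\hgt(g)|\leq h_n$ for every $u\in U_n$;
\item\label{H2} for all but at most $\ve_nN_n/2$ letters $s\in S_n$,
\begin{equation}\label{eq:rise}
\hgt(g)+48h_n\leq\hgt(z)\leq\hgt(g)+52h_n\qquad\text{for all }z\in K_nsg.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:large}, Lemma \ref{lem:green} applies to the family of all the sets $U_n$ and $S_n$, with constants $e^{h_n}$ and $\beta_n$. Put $\hgt=-\log f$. Its sublevel sets are finite because $f\in\ell^2(G)$, and \ref{H1} is immediate. Every $s\in S_n$ satisfies $f(g)\leq\beta_nf(sg)$, so $\hgt(sg)\leq\hgt(g)+51h_n$. Since $\sum_sf(sg)\leq\beta_nf(g)$, at most $\ve_nN_n/2$ letters satisfy $f(sg)>e^{h_n}N_n^{-1/2}f(g)$. The others have $\hgt(sg)\geq\hgt(g)+49h_n$. Together with \ref{H1}, this gives \ref{H2}.
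\end{proof}

\subsection{Existence of large blocks}
We now fill a sublevel set $\{\hgt\leq r\}$ from the bottom up. Relays well below height $r$ write their outputs inside this set, and relays near or above height $r$ have their outputs outside it. The transition happens at a different height for each level, so it costs each $g$ at most one level.

\begin{proposition}\label{prop:blocks}
Every finite set of sites is contained in the domain of a block.
\end{proposition}

\begin{proof}
Let $\Lambda$ be a finite set of sites, and choose $r$ with $\hgt\leq r$ on its support. A \define{relay} is a pair $(n,g)$ with $g\in M_n$ and $\hgt(g)\leq r-60h_n$. There are finitely many relays, since $h_n\to\infty$. The \define{time} of the relay is $\hgt(g)+h_n$. A letter $s$ is \define{regular} for it if $s\in S_n(g)$ and \eqref{eq:rise} holds. At most $\ve_nN_n$ letters are not regular.

Start from the empty pattern and treat the relays by increasing time, breaking ties arbitrarily. To treat $(n,g)$, first extend the current pattern $p$ to $W_ng$ in any way. Then add to $p$ the \define{piece}
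\[\phi_{n,s}[p,g]\,sg\]
for each regular letter $s$ such that no piece of level greater than $n$ written so far meets $K_nsg$. We ignore empty pieces. The piece above has \define{level} $n$, \define{order} $l=l(s)$, \define{zone} $K_nsg$ and \define{core} $K_{l^2}sg$. The core lies in the zone, and the zone lies in $R_ng$. Since $D_lD_l\subseteq K_{l^2}$, all the sites of the piece and all their neighbors project into the core.

\begin{claim}\label{claim:pieces}
Each step of this process produces a pattern. Moreover:
\begin{enumerate}[label=(\arabic*)]
\item the zone of a piece is not met by any piece of higher level;
\item the zone of a piece of order $l$ is met by at most $l$ pieces of the same level, and they all have order $l$;
\item distinct pieces of the same level have disjoint cores.
\end{enumerate}
\end{claim}

\begin{proof}[Proof of the claim]
We argue by induction along the process. Let $\pi$ be the piece about to be written, with relay $(n,g)$, letter $s$ and order $l$, and let $t$ be the time of its relay. By \ref{H1}, the windows filled so far have support in $\{\hgt\leq t\}$. By \eqref{eq:rise}, the zone of $\pi$ lies in $\{\hgt>t\}$. So this zone avoids those windows, and by construction it avoids the existing pieces of higher level.

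Let $(j,g')$ be a relay with $j<n$ such that $\pi$ meets $R_jg'$. By \eqref{eq:zone}, $g'$ lies in the zone of $\pi$, so the time of $(j,g')$ exceeds $t$. Therefore $\pi$ does not meet the zone of any existing piece of lower level. This preserves (1).

Now consider another piece of level $n$, with relay $(n,g')$ and letter $s'$, whose zone intersects that of $\pi$. Then $s'g'=usg$ with $u\in K_nK_n$. By Proposition \ref{prop:relays}\ref{it:disjoint}, $s'=s$ and $u\in\FC(G)$. So the two pieces have the same order, and $g'=cg$ with $c=s^{-1}us\in E_n\setminus\{1_G\}$. This applies to any two pieces of level $n$ with intersecting zones, so \ref{R2} gives (2). By \ref{R1} we have $c\notin E_{l^2}$. Hence $u\notin K_{l^2}K_{l^2}$, which gives (3).

In each case, no site of $\pi$ is equal to, or a neighbor of, a site where $p$ is already defined. So adding $\pi$ gives a pattern.
\end{proof}

At the end, extend the pattern to $\Lambda$ and call the result $p$. By \eqref{eq:rise},
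\begin{equation}\label{eq:deep}
\hgt\leq r-8h_n\quad\text{on the zone of every piece of level }n.
\end{equation}
It follows that $\supp p\subseteq\{\hgt\leq r\}$. To prove that $p$ is a block, fix $g\in G$ and $k\geq1$. Let $p^{>j}$ be the union of the pieces of level greater than $j$. Call a level $j\in I_k$ \define{critical} if
\[47h_j\leq r-\hgt(g)<61h_j,\]
and \define{obstructed} if $(j,g)$ is not resolved in $p^{>j}$. The next two claims finish the proof.

\begin{claim}
If $j\in I_k$ is neither critical nor obstructed, then $(j,g)$ is resolved in $p$.
\end{claim}

\begin{proof}[Proof of the claim]
Suppose that $\hgt(g)>r-47h_j$. For $y\in Y_j$, \ref{H1} gives $\hgt(yg)>r-48h_j$. By \ref{H2}, the set $K_jsyg$ lies in $\{\hgt>r\}$ for all but at most $\ve_jN_j/2$ letters. So $(j,g)$ is open in $p$.

Otherwise $\hgt(g)\leq r-61h_j$. If $(j,g)$ is served in $p^{>j}$, it is served in $p$. If not, it is open in $p^{>j}$. Let $y\in Y_j$ with $yg\in M_j$. By \ref{H1}, $(j,yg)$ is a relay. It wrote its piece for every letter $s$, except for at most $\ve_jN_j$ letters that are not regular, and at most $\ve_jN_j$ letters for which $p^{>j}$ meets $K_jsyg$. Thus $(j,yg)$ is correct in $p$. So $(j,g)$ is served in $p$, with $\tau=g$.
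\end{proof}

\begin{claim}
At most one level in $I_k$ is critical or obstructed.
\end{claim}

\begin{proof}[Proof of the claim]
As $h_{j+1}\geq8h_j$, at most one level is critical. Suppose that some $j\in I_k$ is obstructed. We show that no other level in $I_k$ is obstructed and that none is critical.

Some piece of level greater than $j$ meets $R_jg$. Let $\pi_j$ be such a piece of least level $n$, and let $l$ be its order. By \eqref{eq:zone}, $R_jg$ lies in the zone of $\pi_j$. By the choice of $n$ and Claim \ref{claim:pieces}, at most $l$ pieces of $p^{>j}$ meet $R_jg$, and they all have level $n$ and order $l$.

If $l\leq k$, their supports have at most $k|D_k|$ points in total. For each $y\in Y_j$, a given point belongs to $K_jsyg$ for at most $|K_j|$ letters $s$. By \eqref{eq:large}, $(j,g)$ would then be open in $p^{>j}$, which is not the case.

Hence $l>k$, and the last level $j^*$ of $I_k$ satisfies $j^*<l^2\leq n$. By \eqref{eq:zone} at level $l^2$, the set $R_{j^*}g$ lies in the core of $\pi_j$. By Claim \ref{claim:pieces}, no other piece of level at least $n$ meets $R_{j^*}g$. In particular $p^{>j}$ and $\pi_j$ have the same restriction to $\N\times R_jg$, so $(j,g)$ is not resolved in $\pi_j$.

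Suppose that $j'\in I_k$ is also obstructed. Both $\pi_j$ and $\pi_{j'}$ meet $R_{j^*}g$. Applying the previous paragraph to the one of lower level, we get $\pi_j=\pi_{j'}$. This piece is a translate of an element of $\cB_l$ with $l>k$, so it is $k$-safe. Therefore $j=j'$.

Finally, $g$ lies in the zone of $\pi_j$. By \eqref{eq:deep}, $r-\hgt(g)\geq8h_n\geq64h_{j^*}$, so no level in $I_k$ is critical.
\end{proof}

Thus $p$ is $k$-safe for every $k$, and its domain contains $\Lambda$.
\end{proof}

\section{Applications to topological minimal self-joinings}\label{sec:TMSJ}

We keep the notation of Section \ref{sec:construction} and define
\[X=\{x\in\Omega\mid\text{every pattern }p\subseteq x\text{ extends to a block}\}.\]
This set is closed, and it is invariant because translates of blocks are blocks. To see that it is non-empty, take blocks defined on $V_1,V_2,\dots$ (Proposition \ref{prop:blocks}), extend them to points of $\Omega$, and pass to a limit point. By \eqref{eq:free}, the system $(X,T,G)$ is free, and in particular infinite.

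\subsection{Density of orbits}
All three theorems follow from the next statement.

\begin{proposition}\label{prop:dense}
Let $O_1,\dots,O_m\subseteq X$ be non-empty open sets. There is a finite symmetric set $E\subseteq\FC(G)$ with the following property. If $x_1,\dots,x_m\in X$ satisfy $T^cx_a\neq x_{a'}$ for all $a\neq a'$ and $c\in E$, then there is $g\in G$ such that $T^gx_a\in O_a$ for all $a$.
\end{proposition}

\begin{proof}
By the definition of $X$, there are blocks $b_1,\dots,b_m$ such that every point of $X$ extending $b_a$ lies in $O_a$. Choose $l\geq m$ such that their domains lie in $V_l$. Then $b_a\in\cB_l$. Put $E=E_{l^2}$.

Let $x_1,\dots,x_m$ be as in the statement. Choose $k\geq l$ so large that $T^cx_a$ and $x_{a'}$ differ on $V_k$ for all $a\neq a'$ and $c\in E$. Let $\Lambda$ be a finite set of sites that contains $W_nY_n$, $V_kS_nY_n$ and $\{1\}\times R_n$ for all $n\in I_k$. For each $a$, the restriction of $x_a$ to $\Lambda$ extends to a block. No pair $(n,1_G)$ with $n\in I_k$ is open in that block. So all but at most one of these pairs are served in it, and hence in $x_a$, since the sites involved lie in $\Lambda$.

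As $|I_k|=2k+1>m$, there is $n\in I_k$ such that $(n,1_G)$ is served in every $x_a$. Let $\tau_1,\dots,\tau_m$ be the corresponding elements in Definition \ref{def:resolved}. By Proposition \ref{prop:relays}\ref{it:common}, there is $y\in Y_n$ with $y\tau_a\in M_n$ for all $a$. Then $(n,y)$ is correct in every $x_a$.

By \ref{R3}, at least $\theta_nN_n$ letters $s$ satisfy $\phi_{n,s}(T^yx_a)=b_a$ for all $a$. The $m$ correctness conditions exclude at most $2m\ve_nN_n<\theta_nN_n$ letters. So some letter $s$ satisfies $b_asy\subseteq x_a$ for all $a$. This means that $b_a\subseteq T^{sy}x_a$, and we take $g=sy$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By Proposition \ref{prop:dense}, points from distinct $\FC(G)$-orbits form a tuple with dense orbit. The case $m=1$ shows that $X$ is minimal. Conversely, suppose that $x_{a'}=T^cx_a$ with $a\neq a'$ and $c\in\FC(G)$. The orbit of $(x_a,x_{a'})$ lies in the union of the graphs of the finitely many maps $T^{gcg^{-1}}$. This is a closed proper subset of $X^2$, because $X$ is infinite.

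The space $X$ is zero-dimensional, so it remains to prove expansiveness. Take non-empty open sets $O_1,O_2$ at positive distance, and the set $E$ of Proposition \ref{prop:dense}. Let $x\neq x'$. If $x'=T^cx$ with $c\in E$, then by \eqref{eq:free} the two points differ on a finite set of sites that depends only on $E$. Otherwise some $T^g$ sends $(x,x')$ into $O_1\times O_2$. So $X$ is expansive, and is conjugate to a subshift.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $\bar G$ be the quotient of $G$ by its largest amenable normal subgroup. It is non-amenable and has no non-trivial amenable normal subgroup, so $\FC(\bar G)$ is trivial. In the $\bar G$-system of Theorem \ref{thm:A}, every tuple of distinct points has a dense orbit. Viewed as a $G$-system, it has $\infty$-fold sTMSJ.

If $\FC(G)=Z(G)$, the free $G$-system of Theorem \ref{thm:A} has $\infty$-fold sTMSJ. The converse is the observation in \cite[Remark 5.3]{BDP}. If $c\in\FC(G)\setminus Z(G)$ and the action is free, then $x$ and $T^cx$ lie in distinct $Z(G)$-orbits, while the orbit of $(x,T^cx)$ is not dense.
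\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
The first assertion is Theorem \ref{thm:A} with $\FC(G)=\{1_G\}$. It implies that the orbit closure of a tuple is the set of all tuples satisfying the equalities that hold between its coordinates. This describes the closed invariant subsets of $X^m$. For $m=2$, the non-empty ones are the diagonal and $X^2$. Applying this to the orbit closure of a pair, to the equivalence relation of a factor map, and to the graph of an automorphism gives the last three assertions.
\end{proof}

\subsection{Amenable groups}
Our results say nothing about amenable groups, and Proposition \ref{prop:relays} is false for all of them. Indeed, take $L=\{1_G\}$ and $m=1$. By \ref{it:common}, a left-invariant mean gives $M$ mass at least $1/|Y|$. By \ref{it:size} and \ref{it:disjoint}, it gives $M$ mass at most $1/((1-\ve)N)$, which is smaller for large $N$.

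Both behaviors occur among amenable groups. The order of TMSJ is bounded for $\Z^d$ and for the Heisenberg groups \cite{King,BDP}, whereas $\bigoplus_{\N}\Z/2\Z$ has TMSJ of all orders \cite{KKL}. We do not know whether every finitely generated group for which the order is bounded must be virtually nilpotent.

\end{document}
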